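# The Bombieri–Giusti inequality under a lower Ricci curvature bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Sobolev–Poincaré and Harnack inequalities of Bombieri and Giusti on area-minimizing boundaries in manifolds with Ricci curvature bounded below. The boundaries may be singular, the manifolds may be arbitrarily collapsed, and the constants depend only on the dimension. We deduce the Bombieri–De Giorgi–Miranda gradient estimate under a Ricci bound alone, and the splitting conjecture of Colombo, Gama, Mari and Rigoli. The same method proves the inequality for minimizers of even anisotropic surface energies.

## 1. Introduction

Let $N$ be a complete connected Riemannian manifold of dimension $m=n+1\ge3$. Let $E$ minimize perimeter under compactly supported perturbations in an open set $O\subset N$. Write $\Sigma$ for the support of its perimeter measure in $O$, and $\sigma=\mathcal H^n|_\Sigma$. By the regularity theory [Gi], $\Sigma=\mathcal R\cup\mathcal S$, where $\mathcal R$ is a smooth embedded minimal hypersurface and $\mathcal S$ is relatively closed with $\mathcal H^{n-2}(\mathcal S)=0$.

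Bombieri and Giusti [BG] proved that in $\mathbb R^m$ every such $\Sigma$ satisfies a uniform Neumann–Poincaré inequality, and hence a Harnack inequality. Minimality alone is not enough, as the catenoid shows. On $N$ itself, both inequalities follow from a lower Ricci bound. We show that area-minimizing boundaries inherit them with no further hypothesis.

### Previous results

The strongest results I know are due to Ding [D1]. He proved the Neumann–Poincaré inequality in two cases:

- for area-minimizing hypersurfaces in *almost Euclidean* balls, which have almost nonnegative Ricci curvature and almost maximal volume;
- for minimal *graphs* over balls with a lower Ricci bound, with constants depending on a *lower volume bound*.

Michael–Simon inequalities are known under sectional [Br] and intermediate Ricci [P1] bounds. The recent preprint [P2], whose text I have not seen, concerns an $L^2$ Michael–Simon inequality under $\mathrm{Ric}\ge0$. Such inequalities hold on the catenoid, so they do not imply the Neumann–Poincaré or Harnack inequality.

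Colombo, Gama, Mari and Rigoli [CGMR] made the following conjecture: *if a complete manifold $M$ with $\mathrm{Ric}\ge0$ carries a nonconstant entire minimal graph of at most linear growth on one side, then every tangent cone at infinity of $M$ splits off a line.* This was known under each of these additional assumptions:

- Euclidean volume growth [D1], following [DJX];
- parabolicity, or a quadratically decaying lower bound on a radial intermediate Ricci curvature [CGMR];
- growth rate below a small dimensional constant [D2].

The recent local gradient estimates of [LX] still assume a Hessian comparison for the distance function.

### New results

**Theorem A.** *There are $C,\Lambda$, depending only on $n$, with the following property. Suppose $\mathrm{Ric}\ge-n(\Lambda r)^{-2}$ on $B_{\Lambda r}(p)$, that $E$ minimizes perimeter in this ball, and that $p\in\Sigma$. Then every locally Lipschitz $f$ on $\mathcal R$ satisfies*
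$$
\inf_{c\in\mathbb R}\left(\frac1{\sigma(B_r(p))}\int_{B_r(p)}|f-c|^{\frac n{n-1}}d\sigma\right)^{\frac{n-1}n}
\le\frac{Cr}{\sigma(B_r(p))}\int_{B_{\Lambda r}(p)}|\nabla^\Sigma f|\,d\sigma .
$$

**Corollary B.** *Under the same hypotheses, with a larger $\Lambda(n)$, let $f\ge0$ be smooth and bounded on $\mathcal R$, and put $B=B_r(p)\cap\mathcal R$.*

1. *If $\Delta_\Sigma f\le r^{-2}f$, then $\int_Bf\,d\sigma\le C\sigma(B)\inf_Bf$.*
2. *If $\Delta_\Sigma f=0$, then $\sup_Bf\le C\inf_Bf$.*

**Theorem C.** *Let $M^n$ be complete, with $\mathrm{Ric}\ge-nR^{-2}$ on $B_R(x_0)$. If $u$ solves the minimal surface equation on $B_R(x_0)$, then*
$$
|\nabla u(x_0)|\le C\exp\left(C\,\frac{u(x_0)-\inf_{B_R(x_0)}u}{R}\right),\qquad C=C(n).
$$
*Consequently, the conjecture of Colombo, Gama, Mari and Rigoli is true.*

**Theorem D.** *Let $F$ be an even norm on $\mathbb R^m$ that is smooth with $D^2(F^2)>0$ away from the origin. Theorem A and Corollary B hold for sets minimizing $\int_{\partial^*E}F(\nu)\,d\mathcal H^n$, with constants depending only on $n$ and $F$.*

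I know of no earlier proof of Theorem D for general $F$. For related recent half-space and growth theorems, see [P3, P4].

### Method

The starting point is the idea of Ding, Jost and Xin [DJX]. For a solution $h$ of the minimal surface equation, $\log\sqrt{1+|\nabla h|^2}$ satisfies a Bochner formula that involves only Ricci curvature. Combined with integral estimates from the equation, it leads to a gradient bound. That bound transfers the ambient Poincaré inequality to the hypersurface.

We apply this scheme to an *auxiliary* minimal graph over the complement of $\Sigma$. Its boundary values approximate a small multiple of the indicator of a set $A\subset\Sigma$. The main new observation is that the boundary flux in the Bochner formula is controlled by $\mathcal H^{n-1}(\partial A)$ alone. De Giorgi iteration then gives $|\nabla h|\le4$ up to an $L^1$ error of that size.

Solving a Dirichlet problem on the sides of a minimal hypersurface, so that only Ricci curvature enters, is an idea of Choi and Wang [CW]. They used harmonic functions and Reilly's formula.

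## 2. Preliminaries

Constants $C,c>0$ depend only on $n$, and $|\cdot|$ denotes volume. Call $B_r(x)$ **admissible** if $x\in\Sigma$, $B_{100r}(x)\subset O$, and $\mathrm{Ric}\ge-nr^{-2}$ on $B_{100r}(x)$.

For such a ball we use Bishop–Gromov comparison and the ambient Sobolev–Poincaré inequality [Bu, HK]. The latter says that for $s\le4r$, $B=B_s(x)$ and $\varphi\in BV(B)$ with mean $\bar\varphi$,
$$
\left(\frac1{|B|}\int_B|\varphi-\bar\varphi|^{m/n}\right)^{n/m}\le\frac{Cs}{|B|}\,|D\varphi|(B).\tag{2.1}
$$

To **normalize** an admissible ball, we rescale the metric so that $r=1$. We then divide volume, $\sigma$ and $\mathcal H^{n-1}$ by the same number $|B_1|$.

**The two sides.** Write $\Omega=O\setminus\Sigma=\Omega_+\sqcup\Omega_-$, where $\Omega_\pm$ are open and $\Omega_+=E\cap O$ almost everywhere. Let
$$\widehat\Omega=(\Omega_+\cup\mathcal R)\sqcup(\Omega_-\cup\mathcal R).$$
This is a smooth manifold whose boundary consists of two copies of $\mathcal R$. Let $\nu$ be its outer normal. A function on $\widehat\Omega$ may have different values on the two copies.

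**Cutting off the singular set.** Let $K\subset O$ be compact. Cover $\mathcal S\cap K$ by finitely many balls $B_{\rho_i}(y_i)$ centred on it, with the $\rho_i$ and $\sum\rho_i^{n-2}$ arbitrarily small. The minimum of the usual radial cutoffs is a Lipschitz function $0\le\chi\le1$ that vanishes near $\mathcal S\cap K$ and satisfies
$$
1-\chi^2+|\nabla\chi|+|\nabla\chi|^2\le3\sum_i\rho_i^{-2}\mathbf 1_{B_{2\rho_i}(y_i)}.\tag{2.2}
$$
The integral of the left side can therefore be made small *simultaneously* for all measures obeying a common bound $\mu(B_\rho(y))\le M_0\rho^n$ for $y\in K$ and $\rho\le\rho_0$.

**Lemma 1.**

(a) *If $\varphi\ge0$ is bounded and locally Lipschitz on $\widehat\Omega$, and vanishes outside a compact subset of $O$, then*
$$\int_{\partial\widehat\Omega}\varphi\le\int_\Omega|\nabla\varphi|.$$

(b) *For a normalized ball, if in addition $\varphi$ has compact support in $\widehat\Omega$ and vanishes outside $B_2$, then*
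$$\|\varphi\|_{m/n}\le C\int_\Omega(|\nabla\varphi|+\varphi).$$

(c) *For an admissible ball,*
$$|\Omega_\pm\cap B_r|\ge c|B_r|,\qquad c|B_r|/r\le\sigma(B_r)\le C|B_r|/r.$$

*Proof.* (a) By (2.2), Fatou's lemma and smoothing, we may assume $\varphi\in C_c^\infty(\widehat\Omega)$. Compare $\Omega_\pm$ with $\Omega_\pm\setminus\{\varphi>s\}$. For almost every $s>0$, the part of the corresponding copy of $\mathcal R$ where $\varphi>s$ has area at most $\mathcal H^n(\Omega_\pm\cap\{\varphi=s\})$. Integrate in $s$ and use the coarea formula.

(b) As a $BV$ function on $N$, $\varphi$ has jump part of mass at most $\int_{\partial\widehat\Omega}\varphi$. Apply (a) and (2.1).

(c) Normalize. The upper bound follows from (a). Put $y(s)=|\Omega_\pm\cap B_s|>0$. Radial cutoffs in (a) give $\sigma(B_s)\le y'(s)$ for almost every $s$. Thus $\Omega_\pm\cap B_s$ has perimeter at most $2y'(s)$.

By (2.1), $y^{n/m}\le C(y'+y)$ on $(0,1)$. Divide by $y^{n/m}$ and integrate to get $y(1)\ge c$. Finally, apply (2.1) to $\mathbf 1_E$. ∎

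By (c) and Bishop–Gromov, if $B_s(x)$ is admissible then
$$
\sigma(B_s(x))\le C(s/\rho)^n\,\sigma(B_\rho(x)),\qquad 0<\rho\le s.\tag{2.3}
$$

## 3. The auxiliary minimal graph

The next lemma is purely qualitative. No constant from its proof enters the later estimates.

**Lemma 2.** *Let $f\in C^\infty(\mathcal R)$ with $0\le f\le\tau\le1$. There is $h\in C^\infty(\widehat\Omega)$ such that*
$$
\operatorname{div}\frac{\nabla h}{\sqrt{1+|\nabla h|^2}}=0,\qquad 0\le h\le\tau,\qquad h=f\ \text{ on }\partial\widehat\Omega .
$$

*Proof.* We use two local facts [Sp, Theorems 1.1 and 1.5]. The Dirichlet problem with continuous data is solvable on small geodesic balls. On a small ball of radius $s$, the gradient of a solution at the centre is bounded in terms of $s^{-1}\operatorname{osc}h$ and the local geometry.

Together with the comparison and strong maximum principles, these facts make Perron's method available. On each of $\Omega_\pm$, let $h$ be the supremum of the continuous subsolutions that are at most $\tau$ and have upper limit at most $f(y)$ at every $y\in\mathcal R$. Then $h$ is a smooth solution and $0\le h\le\tau$.

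For boundary regularity we use Jenkins–Serrin barriers, as in [GT, §14.3]. Fix $y_0\in\mathcal R$ and a small disc $D_0\Subset\mathcal R$ about it. Let $D$ be a one-sided normal collar $\{0<d<d_0\}$ over $D_0$, where $d$ is the distance to $\mathcal R$. Since $\mathcal R$ is minimal, $\Delta d=O(d)$.

Choose a smooth $\zeta:D_0\to[0,1]$ that is $0$ near $y_0$ and $1$ near $\partial D_0$. Extend $f$ and $\zeta$ constantly along normal geodesics, and set
$$
h_\pm=f\pm2\zeta\pm\psi(d),\qquad \psi(d)=\mu^{-1}\log(1+\ell d),\qquad d_0=(e^{2\mu}-1)/\ell .
$$
Let $\mathcal Mq=(1+|\nabla q|^2)\Delta q-\nabla^2q(\nabla q,\nabla q)$. Using $\nabla^2d(\nabla d,\cdot)=0$ and $\psi''<0$, we find that, whenever $\psi'\ge1$,
$$
\pm\mathcal Mh_\pm\le\psi''+K_0(\psi')^2(1+d\psi'),\tag{3.1}
$$
with $K_0$ independent of $\mu$ and $\ell$.

Now $\psi''=-\mu(\psi')^2$ and $d\psi'\le1/\mu$. Take $\mu=2K_0+1$, and then take $\ell$ large. The collar is then thin, $\psi'\ge1$ on it, and the right side of (3.1) is negative.

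On $\partial D\setminus D_0$ we have $h_+\ge2$ and $h_-\le-1$. Hence every member of the Perron class lies below $h_+$ in $D$. Also $\max(h_-,0)$, extended by zero, belongs to the class. Therefore $|h-f|\le\ell d$ near $y_0$.

The interior gradient estimate on the balls $B_{d(y)/2}(y)$ now bounds $|\nabla h|$ near $y_0$. The equation is thus uniformly elliptic there, with smooth boundary and smooth data. Boundary $C^{1,\alpha}$ regularity [Li] and Schauder theory give smoothness up to $\mathcal R$. ∎

## 4. The main estimate

Let $g\in C^\infty(\mathcal R)$ have $0$ as a regular value. Put $A=\{g>0\}$ and $\Gamma=\{g=0\}$.

**Proposition 3.** *If $B_s=B_s(x)$ is admissible and $0<\rho\le s/2$, then*
$$
\min\{\sigma(B_\rho\cap A),\ \sigma(B_\rho\setminus A)\}\le C\,\frac\rho s\,\sigma(B_\rho)+Cs\,\mathcal H^{n-1}(\Gamma\cap B_{2s}).
$$

*Proof.* Normalize $B_s$. Put $\gamma=\mathcal H^{n-1}(\Gamma\cap B_2)$, which we may assume finite.

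Fix a smooth nondecreasing function $\beta$ that is $0$ on $(-\infty,-1]$, is $1$ on $[1,\infty)$, is convex on $(-\infty,0]$ and is concave on $[0,\infty)$. Let $\tau\in(0,1]$ be a constant to be chosen in Step 4. Until then, all constants $C$ are independent of $\tau$.

For $t>0$, let $h=h_t$ be given by Lemma 2 with data $f_t=\tau\beta(g/t)$. Set
$$
v=\sqrt{1+|\nabla h|^2},\qquad w=\frac1v,\qquad Y=\frac{\nabla h}v,\qquad G=I-Y\otimes Y,\qquad V=\nabla_YY.
$$
Then $\operatorname{div}Y=0$, $|Y|\le1$ and $v^{-2}I\le G\le I$. Since $\nabla Y=v^{-1}G\,\nabla^2h$, we have
$$
V=G\nabla\log v,\qquad
\operatorname{div}V=v^{-2}\operatorname{tr}\big((G\nabla^2h)^2\big)+\mathrm{Ric}(Y,Y)\ge-n.\tag{4.1}
$$
This is the Bochner formula [DJX, (2.5)], written on the base.

**Step 1: the area estimate.** Let $\varphi\ge0$ be Lipschitz with compact support in $\widehat\Omega$. Integration by parts and Lemma 1(a) give
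$$
\int_\Omega\varphi\,(v-v^{-1})=\int_\Omega\varphi\langle Y,\nabla h\rangle
=-\int_\Omega h\langle Y,\nabla\varphi\rangle+\int_{\partial\widehat\Omega}h\varphi\langle Y,\nu\rangle
\le2\tau\int_\Omega|\nabla\varphi|.\tag{4.2}
$$
By (2.2) and Fatou's lemma, the resulting inequality also holds for Lipschitz $\varphi\ge0$ with compact support in $O$. Radial cutoffs give
$$
\int_{B_2\cap\{v>2\}}v\le C\tau,\qquad
\int_{B_q(y)}v\le M_0q^n\quad(y\in\overline{B_2},\ q\le1).\tag{4.3}
$$
Here $M_0$ may depend on the manifold, but it does not depend on $t$.

Thus, for each $\varepsilon>0$, (2.2) provides a single cutoff $\chi$, vanishing near $\mathcal S\cap\overline{B_2}$, such that
$$
\int_{B_2}(1-\chi^2+|\nabla\chi|^2)\,v\le\varepsilon\qquad\text{for all }t.\tag{4.4}
$$

**Step 2: the boundary flux.** Fix $k\in[\frac14,\frac12]$ and put $z=(k-w)_+$. Fix a Lipschitz function $0\le\eta\le1$ on $N$ that vanishes outside $B_2$ and near $\mathcal S$. We claim that
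$$
\limsup_{t\to0}\int_{\partial\widehat\Omega}\eta^2z^2\langle V,\nu\rangle\le C\gamma.\tag{4.5}
$$

Work on one copy of $\mathcal R$, and write $Y=T+b\nu$ with $T$ tangential. Since $\operatorname{div}Y=0$,
$$
\langle V,\nu\rangle=\langle\nabla_TY,\nu\rangle-b\operatorname{div}_\Sigma Y.\tag{4.6}
$$
Since $\mathcal R$ is minimal, this equals
$$
T(b)-b\operatorname{div}_\Sigma T-\langle\nabla_T\nu,T\rangle .
$$
Now $T=\nabla^\Sigma f_t/v$, so this expression vanishes on $\{|g|>t\}$.

It remains to treat the layer $K_t=\operatorname{spt}\eta\cap\{|g|\le t\}$. It is compact in $\mathcal R$, and $\sigma(K_t)\to0$. For small $t$, the field $e=\nabla^\Sigma g/|\nabla^\Sigma g|$ is smooth on a fixed neighbourhood of $K_t$. Write $O(1)$ for quantities bounded on $K_t$ independently of $t$. They may depend on $\Sigma$, $g$ and $\eta$, but their integrals over $K_t$ tend to zero.

Define the angles
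$$
\alpha=\arctan|\nabla^\Sigma f_t|,\qquad \theta=\arctan(\partial_\nu h\,\cos\alpha).
$$
Then $w=\cos\alpha\cos\theta$ and $b=\sin\theta$, while $T=ae$ with $a=\sin\alpha\cos\theta$. As $|a|,|b|\le1$,
$$
\langle V,\nu\rangle=a\,\partial_eb-b\,\partial_ea+O(1)
=\sin\alpha\,\partial_e\theta-\sin\theta\cos\theta\cos\alpha\,\partial_e\alpha+O(1).
$$

We have no bound on $\partial_e\theta$, so we integrate it by parts. Put
$$
\Phi(\alpha,\theta)=\sin\alpha\int_0^\theta(k-\cos\alpha\cos q)_+^2\,dq .
$$
This function is $C^1$, satisfies $|\Phi|+|\Phi_\alpha|\le C$, and vanishes when $\alpha=0$. By the chain rule,
$$
z^2\langle V,\nu\rangle\le\operatorname{div}_\Sigma\big(\Phi(\alpha,\theta)\,e\big)+C|\nabla^\Sigma\alpha|+O(1).\tag{4.7}
$$
The field $\Phi e$ is bounded and vanishes outside the layer. Hence
$$\int\eta^2\operatorname{div}_\Sigma(\Phi e)\,d\sigma=-\int\Phi\,\partial_e(\eta^2)\,d\sigma\longrightarrow0 .$$

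For the remaining term, differentiate $\tan\alpha=\tau t^{-1}\beta'(g/t)|\nabla^\Sigma g|$:
$$
\nabla^\Sigma\alpha=\tau t^{-2}\cos^2\!\alpha\;\beta''(g/t)\,|\nabla^\Sigma g|^2\,e+\sin\alpha\cos\alpha\,\nabla^\Sigma\log|\nabla^\Sigma g|.
$$
The last term is $O(1)$, and $g\,\beta''(g/t)\le0$. Therefore
$$|\nabla^\Sigma\alpha|\le-\operatorname{sgn}(g)\,\partial_e\alpha+O(1).$$
Integrating by parts separately on $\{g<0\}$ and $\{g>0\}$ gives
$$
\int\eta^2|\nabla^\Sigma\alpha|\,d\sigma\le2\int_\Gamma\eta^2\alpha\,d\mathcal H^{n-1}+o(1)\le\pi\gamma+o(1).\tag{4.8}
$$
Adding the contributions of the two copies of $\mathcal R$ proves (4.5).

**Step 3: a Caccioppoli inequality.** On $\{w<k\}$ we have $V=vG\nabla z$. There, by (4.1) and Cauchy–Schwarz,
$$
\begin{aligned}
\operatorname{div}(\eta^2z^2V)&\ge2\eta^2zv\langle G\nabla z,\nabla z\rangle+2\eta z^2v\langle G\nabla z,\nabla\eta\rangle-n\eta^2z^2\\
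&\ge\eta^2zv\langle G\nabla z,\nabla z\rangle-z^3v|\nabla\eta|^2-n\eta^2z^2 .
\end{aligned}
$$
Integrate over $\widehat\Omega$ and use (4.5). As $t\to0$,
$$
\int_\Omega\eta^2zv\langle G\nabla z,\nabla z\rangle\le C\int_{\{w<k\}}(|\nabla\eta|^2+\eta^2)\,v+C\gamma+o(1).\tag{4.9}
$$

**Step 4: iteration.** For $j\ge0$, put $r_j=1+2^{-j}$, $k_j=r_j/4$ and $\delta_j=k_j-k_{j+1}=2^{-j-3}$. Define
$$
S_j=\Omega\cap B_{r_j}\cap\{w<k_j\},\qquad X_j=\limsup_{t\to0}\int_{S_j}v .
$$
By (4.3), $X_0\le C\tau$.

Let $\eta_j$ be a radial cutoff that is $1$ on $B_{r_{j+1}}$ and $0$ outside $B_{r_j}$, with $|\nabla\eta_j|\le2^{j+1}$. With $\chi$ from (4.4) and $z=(k_j-w)_+$, set
$$
\varphi=\chi\eta_j\min\{1,z^2/\delta_j^2\},\qquad Q=\int_\Omega(|\nabla\varphi|^2+\varphi^2).
$$
In $\Omega$, the function $\varphi$ vanishes outside $S_j$ and equals $\chi$ on $S_{j+1}$.

Where $0<z<\delta_j$ we have $v\le4$, so $vG\ge\frac14I$ and
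$$|\nabla(z^2/\delta_j^2)|^2\le16\,\delta_j^{-3}\,zv\langle G\nabla z,\nabla z\rangle .$$
Thus (4.9) with $\eta=\chi\eta_j$, together with (4.4), gives
$$
\limsup_{t\to0}Q\le C\,32^j(X_j+\gamma+\varepsilon).
$$

Hölder's inequality and Lemma 1(b), applied to $\varphi^2$, give
$$
\|\varphi\|_2^2\le|S_j|^{1/m}\|\varphi^2\|_{m/n}\le C|S_j|^{1/m}\|\varphi\|_2\,Q^{1/2}.
$$
On $S_j$ we have $v\ge2$, hence $v\le\frac43(v-v^{-1})$. Applying (4.2) to $\varphi^2$, we obtain
$$
\int_{S_{j+1}}v\le\varepsilon+\int_\Omega\varphi^2v\le\varepsilon+C\|\varphi\|_2\,Q^{1/2}\le\varepsilon+C|S_j|^{1/m}Q .
$$
Use $|S_j|\le\int_{S_j}v$. Let $t\to0$ and then $\varepsilon\to0$. This yields
$$
X_{j+1}\le C_1\,32^j\,X_j^{1/m}(X_j+\gamma),\qquad C_1=C_1(n).
$$

Now fix $\tau=\tau(n)$ so small that the bound $X_0\le C\tau$ implies $2C_1X_0^{1/m}\le32^{-m}$. Either $X_j\le\gamma$ for some $j$, or induction gives $X_j\le32^{-mj}X_0$ for all $j$. In both cases $\inf_jX_j\le\gamma$. Hence
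$$
\limsup_{t\to0}\int_{B_1\cap\{v>4\}}v\le\gamma.\tag{4.10}
$$

**Step 5: return to $\Sigma$.** The function $h$ is bounded and continuous across $\mathcal R$, and its gradient is integrable on $B_2$. Since $\mathcal H^n(\mathcal S)=0$, it belongs to $W^{1,1}(B_2)$.

Let $\bar h$ be its mean on $B_{2\rho}$. Apply Lemma 1(a) to $|h-\bar h|$ times a radial cutoff, and then use (2.1) and (4.10):
$$
\int_{B_\rho}|f_t-\bar h|\,d\sigma\le\int_{B_{2\rho}}\Big(|\nabla h|+\frac{|h-\bar h|}\rho\Big)\le C\int_{B_{2\rho}}|\nabla h|\le C\big(|B_{2\rho}|+\gamma\big)+o(1).
$$
As $t\to0$, $f_t\to\tau\mathbf 1_A$ in $L^1(B_\rho,\sigma)$. The lower limit of the left side is therefore at least
$$\tau\min\{\sigma(B_\rho\cap A),\ \sigma(B_\rho\setminus A)\}.$$
Finally, $|B_{2\rho}|\le C\rho\,\sigma(B_\rho)$ by Lemma 1(c). ∎

## 5. Proof of Theorem A

Write $B=B_r(p)$. All balls below are centred in $B\cap\Sigma$ and have radius at most $10\lambda r$, where $\lambda=\lambda(n)$ is fixed in the proof. With $\Lambda=2000\lambda$, they are all admissible.

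Let $A,\Gamma$ be as in Section 4, and suppose $\sigma(A\cap B)\le\frac12\sigma(B)$. We first prove the relative isoperimetric inequality
$$
\sigma(A\cap B)^{\frac{n-1}n}\,\sigma(B)^{\frac1n}\le Cr\,\mathcal H^{n-1}(\Gamma\cap B_{\Lambda r}(p)).\tag{5.1}
$$

For $x\in A\cap B$, consider
$$\vartheta(\rho)=\frac{\sigma(B_\rho(x)\setminus A)}{\sigma(B_\rho(x))}.$$
This vanishes for small $\rho$, because $A$ is open in $\Sigma$. Since $B\subset B_{2r}(x)\subset B_{3r}(p)$, (2.3) gives $\vartheta(2r)\ge\delta_0$ for some $\delta_0(n)\in(0,\frac12]$.

Let $\rho=\rho_x$ be the smallest of the radii $2r,r,r/2,\dots$ with $\vartheta(\rho)\ge\delta_0$. Then $\vartheta(\rho/2)<\frac12$. By (2.3), both $A$ and its complement occupy at least a fixed fraction $\delta(n)>0$ of $\sigma(B_\rho(x))$.

Apply Proposition 3 with $s=\lambda\rho/2$. Choose $\lambda(n)\ge4$ so large that its first term is at most $\frac\delta2\sigma(B_\rho(x))$. We get
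$$
\sigma(B_\rho(x))\le C\rho\,\mathcal H^{n-1}(\Gamma\cap B_{\lambda\rho}(x)).
$$
By (2.3), $\rho\le Cr\big(\sigma(B_\rho(x))/\sigma(B)\big)^{1/n}$. Using (2.3) once more,
$$
\sigma(B_{5\lambda\rho}(x))^{\frac{n-1}n}\,\sigma(B)^{\frac1n}\le Cr\,\mathcal H^{n-1}(\Gamma\cap B_{\lambda\rho}(x)).
$$
Choose a countable disjoint subfamily of the balls $B_{\lambda\rho_x}(x)$ whose fivefold enlargements cover $A\cap B$. Summing, and using the subadditivity of $q\mapsto q^{(n-1)/n}$, proves (5.1).

Now let $f$ be smooth on $\mathcal R$, with median $c$ on $B$. By Sard's theorem, (5.1) applies to $g=\pm(f-c)-q$ for almost every $q>0$. Minkowski's inequality and the coarea formula give
$$
\|(f-c)_\pm\|_{L^{n/(n-1)}(B,\sigma)}\le\int_0^\infty\sigma\big(B\cap\{\pm(f-c)>q\}\big)^{\frac{n-1}n}dq
\le\frac{Cr}{\sigma(B)^{1/n}}\int_{B_{\Lambda r}(p)}|\nabla^\Sigma f|\,d\sigma .
$$
This is the required inequality. The locally Lipschitz case follows by smooth approximation on the manifold $\mathcal R$. ∎

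## 6. Consequences

### Proof of Corollary B

This is the standard deduction of Harnack's inequality from doubling and Sobolev–Poincaré inequalities; see [BG] and [SC, Chapter 2]. We check its inputs.

Doubling is (2.3), and the ambient distance supplies Lipschitz cutoffs. Theorem A applied to $\varphi^2$ gives, for $\varphi$ supported in $B_{8r}(p)$,
$$\|\varphi\|_{2n/(n-1)}^2\le C\big(r^2\|\nabla^\Sigma\varphi\|_2^2+\|\varphi\|_2^2\big),$$
with norms taken for $\sigma/\sigma(B_r(p))$.

Replace $f$ by $f+\varepsilon$. Test the differential inequality with $\chi^2\eta^2f^{q-1}$, where $q<1$, and remove $\chi$ using (2.2). This gives the usual Caccioppoli inequalities for $f^{q/2}$ and, when $q=0$, for $\log f$.

Moser iteration then bounds the mean of $f$ by the means of its small positive powers. It also bounds $\inf f$ from below by the means of its small negative powers. Theorem A applied to $\log f$ gives
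$$\int_{B_{4r}(p)}|\log f-c_0|\,d\sigma\le C\sigma(B_{4r}(p))$$
for some $c_0\in\mathbb R$. The Bombieri–Giusti lemma [SC, Lemma 2.2.6] combines these estimates to give (1).

For harmonic $f$, testing also with $q>1$ gives the local supremum bound, and hence (2). ∎

In particular, suppose $\mathrm{Ric}\ge0$ and $E$ minimizes perimeter in all of $N$. Letting $r\to\infty$ gives three conclusions.

- $\mathcal R$ is connected, by Theorem A applied to a locally constant function.
- Every nonnegative harmonic function on $\mathcal R$ that is bounded on bounded sets is constant.
- If $N=M\times\mathbb R$ and $\emptyset\ne\Sigma\subset M\times[0,\infty)$, then $\Sigma$ is a horizontal slice, since the height is harmonic on $\mathcal R$.

The last statement does not assume that $M$ is parabolic; compare [CM].

### Proof of Theorem C

Let $\Sigma\subset M\times\mathbb R$ be the graph of $u$. By calibration, its subgraph minimizes perimeter in $B_R(x_0)\times\mathbb R$. The function $w=(1+|\nabla u|^2)^{-1/2}$ satisfies the Jacobi equation
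$$\Delta_\Sigma w=-\big(|\mathrm{II}|^2+\mathrm{Ric}(\nu,\nu)\big)w\le nR^{-2}w.$$
Moreover, $w\,d\sigma$ projects to the volume measure of $M$.

Write $\mathbb B$ for balls in $M\times\mathbb R$. Take $r=cR$ with $c(n)$ so small that Lemma 1(c) and Corollary B(1) apply to all balls of radius at most $6r$ centred on the graph over $\overline{B_r(x_0)}$. Put
$$J=\Big\lfloor r^{-1}\big(u(x_0)-\min_{\overline{B_r(x_0)}}u\big)\Big\rfloor .$$
By continuity, there are points $p_0=(x_0,u(x_0)),p_1,\dots,p_J$ on the graph over $\overline{B_r(x_0)}$, with $p_j$ at height $u(x_0)-jr$. Set $I_j=\int_{\mathbb B_{3r}(p_j)}w\,d\sigma$.

Since $\mathbb B_{3r}(p_{j+1})\subset\mathbb B_{6r}(p_j)$, Corollary B(1) and doubling give
$$
I_{j+1}\le C\sigma(\mathbb B_{6r}(p_j))\inf_{\Sigma\cap\mathbb B_{6r}(p_j)}w\le CI_j .
$$
Corollary B(1) and Lemma 1(c) also give $I_0\le C|B_r(x_0)|\,w(p_0)$.

The balls $\mathbb B_{3r}(p_j)$ cover the graph over
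$$U=\{x\in B_r(x_0):u(x)<u(x_0)+r\}.$$
The part of the epigraph in $\mathbb B_r(p_0)$ lies in $U\times(u(x_0)-r,u(x_0)+r)$. Lemma 1(c) therefore gives $|U|\ge c|B_r(x_0)|$. It follows that
$$
c|B_r(x_0)|\le|U|\le\sum_{j=0}^JI_j\le C^{J+1}|B_r(x_0)|\,w(p_0),
$$
which is the gradient estimate.

Now suppose $\mathrm{Ric}\ge0$, and let $u$ be entire and nonconstant. After changing its sign if necessary, assume $u\ge-a(1+\operatorname{dist}(\cdot,o))$. Letting $R\to\infty$ at each point gives $\sup_M|\nabla u|\le Ce^{Ca}$.

By [CGMR, Theorem 8], if a complete manifold with $\mathrm{Ric}\ge0$ carries a nonconstant entire solution with bounded gradient, then every tangent cone at infinity splits off a line. This proves the conjecture. ∎

## 7. Proof of Theorem D

For $F$-minimizers, $\mathcal R$ is smooth and $\mathcal H^{n-2}(\mathcal S)=0$ by [ASS]. The Euler–Lagrange equation is $\operatorname{div}_\Sigma DF(\nu)=0$. Constants may now depend on $F$. Lemma 1 has the same proof, with a constant factor in (a). We give the changes needed in Sections 3 and 4.

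**The auxiliary equation.** Choose a smooth even function $L\ge1$ with $D^2L>0$ and
$$L=\sqrt{1+F^2}\quad\text{on }\{F\ge1\}.$$
A regularized maximum of $\sqrt{1+F(\xi)^2}$ and $\sqrt{3/2+\epsilon|\xi|^2}$, with $\epsilon$ small, has these properties.

We solve $\operatorname{div}DL(\nabla h)=0$. This is the graph equation of the elliptic parametric integrand $|s|L(\xi/s)$. It is solvable on balls and has a scale-invariant interior gradient estimate [GT, Si].

For the barriers, let $\xi=\psi'\nabla d+O(1)$ with $\psi'$ large. Then
$$
D^2L(\xi)\ge c(\psi')^{-3}I,\qquad \psi'D^2L(\xi)=D^2F(\nabla d)+O(1/\psi').
$$
The Euler–Lagrange equation gives $\operatorname{tr}\big(D^2F(\nabla d)\nabla^2d\big)=O(d)$. Since $L$ is even, it follows that
$$
\pm\operatorname{div}DL(\nabla h_\pm)\le(\psi')^{-3}\big(c\psi''+K_0(\psi')^2(1+d\psi')\big).
$$
This replaces (3.1). Taking $\mu$ and then $\ell$ large proves Lemma 2.

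**The interior identities.** Put
$$v=L(\nabla h),\quad w=1/v,\quad Y=DL(\nabla h),\quad G=vD^2L(\nabla h),\quad V=\nabla_YY.$$
Then (4.1) holds with $\mathrm{Ric}=0$. In addition:

- $|Y|\le C$, $|\nabla h|\le Cv$ and $0<G\le CI$;
- $G\ge cI$ where $v\le4$;
- $\langle Y,\nabla h\rangle\ge0$ everywhere, and $\langle Y,\nabla h\rangle=v-v^{-1}$ where $v\ge2$.

These are the only properties of the equation needed in Steps 1, 3, 4 and 5.

**The boundary flux.** Formula (4.6) still holds. Denote its right side by $\mathcal B(Y)$. Direct expansion gives $\mathcal B(qZ)=q^2\mathcal B(Z)$ for any function $q$ and any vector field $Z$ along $\mathcal R$. Also $\mathcal B(DF(\nu))=0$, by $D^2F(\nu)\nu=0$ and the Euler–Lagrange equation.

Outside the layer, $\nabla h$ is normal to $\mathcal R$. Because $F$ is even, $Y$ is then a multiple of $DF(\nu)$ wherever $z>0$. So the flux again vanishes outside the layer.

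Inside the layer, define $\alpha,\theta$ as before. Then $(\nabla h,1)$ is a positive multiple of the unit vector
$$(\sin\alpha\cos\theta\,e+\sin\theta\,\nu,\ \cos\alpha\cos\theta).$$
The functions $DL(\xi/s)$ and $1/L(\xi/s)$ extend smoothly to the closed hemisphere $s\ge0$. Hence $Y$ and $w$ are smooth functions of $(x,\alpha,\theta)$. Their derivatives in the angles, up to second order, are bounded by $C$, and the derivatives involving $x$ are $O(1)$. Therefore
$$
\mathcal B(Y)\le\langle P,\nabla^\Sigma\theta\rangle+C|\nabla^\Sigma\alpha|+O(1),\qquad
P=\langle Y_\theta,\nu\rangle Y^\top-\langle Y,\nu\rangle Y_\theta^\top .
$$

If $\alpha=0$ and $z>0$, both $Y$ and $Y_\theta$ are multiples of $DF(\nu)$, so $P=0$. The tangent field
$$\Psi(x,\alpha,\theta)=\int_0^\theta(z^2P)(x,\alpha,q)\,dq$$
is therefore $C^1$, vanishes at $\alpha=0$, and satisfies $|\Psi|+|\Psi_\alpha|\le C$. The chain rule gives (4.7) with $\Psi$ in place of $\Phi e$. Estimate (4.8) is unchanged, so (4.5) holds.

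This proves Proposition 3 for $F$-minimizers. Section 5 and the proof of Corollary B apply without change. ∎
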